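\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Yg}{Y_\hbar\g}
\newcommand{\cYg}{\widehat{Y_\hbar\g}}
\newcommand{\DYg}{\mathrm{D}Y_\hbar\g}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
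\DeclareMathOperator{\Res}{Res}

\title[The PBW theorem for Yangians and their doubles]{The Poincar\'e--Birkhoff--Witt theorem for Kac--Moody Yangians and their doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a symmetrizable Kac--Moody algebra with Cartan matrix $(a_{ij})$. We prove that Wendlandt's formal shift operator on the Yangian double $\DYg$ is injective for every $\g$. We then determine exactly when the Poincar\'e--Birkhoff--Witt theorem holds: the Yangian $\Yg$ is torsion free, and $\DYg$ is a flat deformation of its classical limit, if and only if for all $i\neq j$ one of $a_{ij}$, $a_{ji}$ divides the other. This condition holds in all affine types and for all symmetric Cartan matrices, but can fail in rank two. When it holds, we compute the graded character of the classical limit. In simply-laced type the answer is given by Kac polynomials.
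\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\g$ be a symmetrizable Kac--Moody algebra with Cartan matrix $(a_{ij})_{i,j\in\I}$. Its Yangian $\Yg$ and Yangian double $\DYg$ are defined by generators and relations. Modulo $\hbar$ they become the enveloping algebras of Lie algebras $\s\rtimes\ddot\h$ and $\ft\rtimes\ddot\h$, which in finite type are $\g[t]$ and $\g[t^{\pm1}]$. The Poincar\'e--Birkhoff--Witt (PBW) problem asks whether these deformations are flat.

In \cite{W}, Wendlandt extended the formal shift homomorphism of $\Yg$ to a homomorphism $\Phi_z$ on $\DYg$. It specializes at each $c\in\C^\times$ to a map $\Phi_c$ from $\DYg$ to the degree completion $\cYg$. He proved that these maps are injective and that $\DYg$ is flat under two hypotheses: the classical limit of $\Phi_1$ is injective, and the Yangian is torsion free \cite[Thm.~6.2]{W}. He verified both in finite and simply-laced affine type. Torsion freeness in the other untwisted affine types was left as a conjecture \cite[Rem.~6.3]{W}.

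\subsection{}
We show that injectivity requires no hypothesis, and that flatness is decided by the following condition:
\begin{equation}\label{Div}\tag{$*$}
\text{for all $i\neq j$, one of the integers $a_{ij}$, $a_{ji}$ divides the other.}
\end{equation}

\begin{theorem}\label{T:main}
Let $\g$ be any symmetrizable Kac--Moody algebra.
\begin{enumerate}[font=\upshape]
\item\label{m1} $\Phi_z$ and $\Phi_c$, for every $c\in\C^\times$, are injective.
\item\label{m2} The following are equivalent:
\begin{enumerate}[font=\upshape]
\item the Cartan matrix satisfies \eqref{Div};
\item $\Yg$ is torsion free, and hence $\Yg\cong U(\s\rtimes\ddot\h)[\hbar]$ as a graded $\C[\hbar]$-module;
\item $\DYg$ is flat, that is, $\DYg\cong U(\ft\rtimes\ddot\h)[\![\hbar]\!]$ as a $\C[\![\hbar]\!]$-module.
\end{enumerate}
\item\label{m3} If \eqref{Div} fails for the pair $i,j$, then $\Yg$ and $\DYg$ contain nonzero $\hbar$-torsion of weight $(1-a_{ij})\alpha_i+(1-a_{ji})\alpha_j$.
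\end{enumerate}
\end{theorem}

Condition \eqref{Div} is automatic for a pair with $a_{ij}a_{ji}\leq5$. It therefore holds in every affine type, twisted or untwisted, including $\mathsf A_1^{(1)}$ and $\mathsf A_2^{(2)}$. It also holds for every symmetric Cartan matrix. The smallest matrix for which the PBW theorem is false is $\left(\begin{smallmatrix}2&-2\\-3&2\end{smallmatrix}\right)$, where torsion occurs in weight $3\alpha_1+4\alpha_2$.

\subsection{}
In indefinite type $\s$ can be larger than a current algebra, so a PBW theorem should come with a formula for its size. For partitions $\lambda,\mu$, let $m_k(\lambda)$ be the multiplicity of $k$ in $\lambda$, and set
\begin{gather*}
\la\lambda,\mu\ra=\sum_{a,b}\min(\lambda_a,\mu_b),\qquad
b_\lambda(q)=\prod_{k\geq1}\prod_{l=1}^{m_k(\lambda)}(1-q^l),\\
P_{ij}(\lambda,\mu)=\sum_{a,b}\min\bigl(\lambda_a\mu_b,\ |a_{ij}|\mu_b,\ |a_{ji}|\lambda_a\bigr).
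\end{gather*}
Write $\Exp(\sum c_{k,\beta}q^kz^\beta)=\prod(1-q^kz^\beta)^{-c_{k,\beta}}$, and fix a total order on $\I$.

\begin{theorem}\label{T:char}
Assume \eqref{Div}, and let $\s_{\beta,k}$ be the component of $\s$ of weight $\beta>0$ and degree $k$. Then $\mathsf R_\beta(q)=(1-q)\sum_k\dim(\s_{\beta,k})q^k$ is a polynomial with coefficients in $\N$. These polynomials are determined by the identity
\[
\sum_{(\lambda^i)_{i\in\I}}
\frac{q^{\sum_{i<j}P_{ij}(\lambda^i,\lambda^j)}}{\prod_i q^{\la\lambda^i,\lambda^i\ra}\,b_{\lambda^i}(q^{-1})}\,z^{\sum_i|\lambda^i|\alpha_i}
=\Exp\Bigl(\sum_{\beta>0}\frac{\mathsf R_\beta(q)}{q-1}z^\beta\Bigr),
\]
where the sum is over $\I$-tuples of partitions and both sides are expanded in $q^{-1}$. If $\g$ is simply laced, then $\mathsf R_\beta$ is the Kac polynomial of its Dynkin diagram.
\end{theorem}

When \eqref{Div} fails, we determine neither the character of $\s$ nor the whole torsion submodule.

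\subsection{}
The PBW theorem for $\Yg$ is due to Levendorskii \cite{Lev} in finite type, and to Guay--Regelskis--Wendlandt \cite{GRW} and Yang--Zhao \cite{YZ} in simply-laced affine type. Multiparameter Yangians of quivers, and their triangular decompositions, are studied in \cite{DPSSV}. We also recall an announcement by Bezerra, Kashuba and Lin of a PBW theorem in untwisted affine types, via quantum toroidal algebras. We have not been able to consult that work and do not use it. We know of no earlier PBW theorem for $\Yg$ in indefinite type, and of no earlier counterexample.

Our proof uses symmetric polynomials satisfying the wheel conditions of Feigin and Odesskii. Their interpretation as correlation functions, and their filtration by specialization, go back to Feigin--Stoyanovsky \cite{FS}; see also Enriquez \cite{En} and Ardonne--Kedem \cite{AK}. Negu\c{t} has related wheel conditions to presentations of quantum loop algebras \cite{N1,N2}. Those results are over a field and do not detect torsion. Closest to Section~\ref{S:flat} are the papers of Jindal--Negu\c{t} \cite{JN} and Muthiah--Weekes \cite{MW}. They describe an integral shuffle algebra of a quiver by divisibility conditions, and relate its Hilbert series to Kac polynomials. In simply-laced type, Proposition~\ref{P:lift} below is essentially contained in their work. Their shuffle algebra is a different integral form from the one given by the presentation of $\Yg$, and they do not treat symmetrizers.

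Two steps carry our argument. First, the Yangian is torsion free in a given weight exactly when every classical wheel polynomial of that weight deforms. Second, when \eqref{Div} holds the deformations can be built one specialization at a time. The obstruction to each step lives in codimension two, where it vanishes by a convexity property of the wheel conditions.

\subsection{Outline}
Section~\ref{S:def} fixes notation. Section~\ref{S:tri} proves the triangular decomposition of $\Yg$, and Section~\ref{S:inj} deduces the injectivity of $\Phi_z$. Section~\ref{S:wheel} reduces flatness to a lifting problem for polynomials. We solve that problem, and finish the proofs of both theorems, in Section~\ref{S:flat}.

\section{Yangians and Yangian doubles}\label{S:def}

We follow the conventions of \cite{W}. Let $\h$ be the Cartan subalgebra of $\g$, and $\ddot\h$ a complement in $\h$ to the span of the simple coroots $\alpha_i^\vee$. Put $d_{ij}=(\alpha_i,\alpha_j)/2$ and $d_i=d_{ii}\in\Z_{>0}$, so that $2d_{ij}=d_ia_{ij}$. We write $i\sim j$ when $a_{ij}<0$, and set $Q_+=\bigoplus_i\N\alpha_i$, where $0\in\N$.

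\subsection{The algebras $\Yg$ and $\DYg$}

\begin{definition}
The Yangian $\Yg$ is the $\C[\hbar]$-algebra generated by $\h$ and $x_{ir}^\pm,h_{ir}$ ($i\in\I$, $r\in\N$), in which $\h$ and the $h_{ir}$ commute and
\begin{gather}
h_{i0}=d_i\alpha_i^\vee,\qquad [h,x_{js}^\pm]=\pm\alpha_j(h)x_{js}^\pm\quad(h\in\h),\label{Y1}\\
[x_{ir}^+,x_{js}^-]=\delta_{ij}h_{i,r+s},\label{Y2}\\
[h_{i,r+1},x_{js}^\pm]-[h_{ir},x_{j,s+1}^\pm]=\pm\hbar d_{ij}(h_{ir}x_{js}^\pm+x_{js}^\pm h_{ir}),\label{Y3}\\
[x_{i,r+1}^\pm,x_{js}^\pm]-[x_{ir}^\pm,x_{j,s+1}^\pm]=\pm\hbar d_{ij}(x_{ir}^\pm x_{js}^\pm+x_{js}^\pm x_{ir}^\pm),\label{Y4}\\
\sum_{\pi\in S_m}\ad(x^\pm_{i,r_{\pi(1)}})\cdots\ad(x^\pm_{i,r_{\pi(m)}})\,x_{js}^\pm=0\quad(i\neq j,\ m=1-a_{ij}).\label{Y5}
\end{gather}
The double $\DYg$ is the $\hbar$-adic completion of the algebra with generators $\h$ and $X_{ir}^\pm,H_{ir}$ ($i\in\I$, $r\in\Z$) and the same relations.
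\end{definition}

The Yangian is $\N$-graded, with $\deg\hbar=1$ and $\deg x_{ir}^\pm=\deg h_{ir}=r$. For an $\N$-graded space $M$ we write $\widehat M=\prod_kM_k$. Let $\s$ and $\ft$ be the Lie algebras with generators $x_{ir}^\pm,h_{ir}$ and $X_{ir}^\pm,H_{ir}$ defined by the relations above at $\hbar=0$, with $\h$ replaced by the span of the coroots. Then $\Yg/\hbar=U(\s\rtimes\ddot\h)$ and $\DYg/\hbar=U(\ft\rtimes\ddot\h)$ \cite[Prop.~3.7]{W}. Here and below, $M/\hbar^n$ means $M/\hbar^nM$.

\subsection{The formal shift operator}
By \cite[Thm.~4.3]{W}, there is a homomorphism $\Phi=\Phi_1:\DYg\to\cYg$ which fixes $\h$ and satisfies
\begin{equation}\label{Phi}
\Phi(X_{ir}^\pm)=\sum_{k\geq0}\binom rk x_{ik}^\pm,\qquad \Phi(H_{ir})=\sum_{k\geq0}\binom rk h_{ik}.
\end{equation}
Its composite with the natural map $\Yg\to\DYg$ is the shift automorphism $\tau_1$ of $\Yg$. We need only two facts about the other maps in Theorem~\ref{T:main}: $\Phi$ factors through $\Phi_z$, and $\Phi_c$ is obtained from $\Phi$ by composing on both sides with automorphisms \cite[Thm.~4.3, Prop.~4.7]{W}. Thus all of them are injective if $\Phi$ is.

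\subsection{Symmetric polynomials}\label{ss:Lambda}
Let $F^\pm$ be the free $\C[\hbar]$-algebra on the $x_{ir}^\pm$. Let $\widetilde Y^\pm$ be its quotient by \eqref{Y4}, and $Y^\pm$ its quotient by \eqref{Y4} and \eqref{Y5}. Let $\DD^\pm$ be defined like $Y^\pm$, with generators $X_{ir}^\pm$, $r\in\Z$, and without completion. These algebras carry a weight grading by $Q_+$, in which a generator with first index $i$ has weight $\alpha_i$.

For $\beta=\sum n_i\alpha_i$, put $|\beta|=\sum n_i$. Let $\Lambda_\beta$ be the ring of polynomials over $\C[\hbar]$ in variables $w_{i,1},\dots,w_{i,n_i}$ ($i\in\I$) which are symmetric in the variables of each \emph{colour} $i$. Identify $x^\pm_{i_1r_1}\cdots x^\pm_{i_Nr_N}$ with the monomial $u_1^{r_1}\cdots u_N^{r_N}$, regarding $u_a$ as a variable of colour $i_a$. Then $\Lambda_\beta$ acts on $F_\beta^\pm$ by multiplication. The power sum $\sum_aw_{i,a}^k$ acts as $\pm D_{ik}$, where $D_{ik}$ is the derivation
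\[
D_{ik}(x_{jr}^\pm)=\pm\delta_{ij}x^\pm_{j,r+k}.
\]
These derivations preserve the span of each family of relations, so $\widetilde Y_\beta^\pm$ and $Y_\beta^\pm$ are $\Lambda_\beta$-modules. The product $e=e_\beta$ of all the variables raises every index by one. Any relation of $\DD^\pm$ is carried to a relation of $Y^\pm$ by a power of $e$, and hence
\[
\DD^\pm_\beta=Y^\pm_\beta[e^{-1}].
\]

\section{Triangular decomposition}\label{S:tri}

\subsection{The Serre elements}
Fix $i\neq j$, and put $p=-a_{ij}$, $\gamma=(p+1)\alpha_i+\alpha_j$ and
\[
S_{ij}=\ad(x_{i0}^+)^{p+1}x_{j0}^+.
\]
The relations \eqref{Y5} for this pair, with the plus sign, span $\Lambda_\gamma S_{ij}$. Write $w=w_{j,1}$, and let $\rho_{ij}:\Lambda_\gamma\to\C[\hbar,w]$ be the substitution
\begin{equation}\label{wheel}
w_{i,k+1}\mapsto w+(k-\tfrac p2)d_i\hbar\qquad(0\leq k\leq p).
\end{equation}
The next lemma is an integral, additive form of an identity of Ding and Jing \cite{DJ}; see also \cite{En}.

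\begin{lemma}\label{L:serre}
The ideal $\Ker\rho_{ij}$ annihilates $S_{ij}$ in $\widetilde Y^+$.
\end{lemma}

\begin{proof}
Put $\eta=d_i\hbar$ and $x(u)=\sum_{r\geq0}x_{ir}^+u^{-r-1}$. On $\widetilde Y^+(\!(u^{-1})\!)$, let $L$ and $R$ be left and right multiplication by $x(u)$, and let $a=\ad x_{i0}^+$ and $\zeta=u-D_{j1}$. The operators $L,R,\zeta$ commute, and $a$ commutes with $\zeta$. Summing \eqref{Y4} against powers of $u$ gives $[x_{i0}^+,x(u)]=-\eta x(u)^2$ and
\[
a\,x_{j0}^+=\bigl((\zeta+\tfrac p2\eta)L-(\zeta-\tfrac p2\eta)R\bigr)x_{j0}^+.
\]
Regard $\eta,\zeta,L,R$ as indeterminates. For a polynomial $f$ in them we obtain $a(f\,x_{j0}^+)=(\nabla f)\,x_{j0}^+$, where
\[
\nabla=(\zeta+\tfrac p2\eta)L-(\zeta-\tfrac p2\eta)R-\eta L^2\partial_L-\eta R^2\partial_R.
\]
Let $\alpha=\zeta/\eta+p/2$. Differentiation in $t$ verifies the first equality in
\[
e^{t\nabla}1=(1+\eta tL)^\alpha(1+\eta tR)^{p-\alpha}
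=\sum_{k\geq0}\binom\alpha k\bigl(\eta t(L-R)\bigr)^k(1+\eta tR)^{p-k}.
\]
Only the term $k=p+1$ contributes to the coefficient of $t^{p+1}$. Therefore
\[
\nabla^{p+1}1=\Theta(\zeta)(L-R)^{p+1},\qquad \Theta(\zeta)=\prod_{k=0}^p\bigl(\zeta-(k-\tfrac p2)\eta\bigr).
\]
Since $[\partial_\zeta,\nabla]=L-R$, we also have
\[
\sum_{r\geq0}D_{ir}(S_{ij})u^{-r-1}=\sum_{k=0}^pa^{p-k}(L-R)a^kx_{j0}^+=(\partial_\zeta\nabla^{p+1}1)\,x_{j0}^+.
\]
The operator $\Theta(\zeta)$ is invertible, so this equals $\Theta'(\zeta)\Theta(\zeta)^{-1}S_{ij}$. Comparing coefficients shows that
$\sum_aw_{i,a}^r-\sum_k(w+(k-\frac p2)\eta)^r$ annihilates $S_{ij}$ for every $r$. These elements generate $\Ker\rho_{ij}$.
\end{proof}

\subsection{The decomposition}
Let $\mathsf S=\Sym(\h\oplus\bigoplus_{i,\,r\geq1}\C h_{ir})$ and $Y^0=\mathsf S[\hbar]$. The following is the Yangian counterpart of a theorem of Hernandez \cite{He}. We give a proof because we need it over $\C[\hbar]$, where torsion may be present.

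\begin{theorem}\label{T:tri}
Multiplication is an isomorphism $Y^-\otimes Y^0\otimes Y^+\to\Yg$, where the tensor products are over $\C[\hbar]$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $\bar Y$ be defined like $\Yg$, but without \eqref{Y4} and \eqref{Y5}. We claim that $F^-\otimes Y^0\otimes F^+\to\bar Y$ is bijective. It is surjective modulo $\hbar$, and therefore surjective, because everything is $\N$-graded.

As in \cite{GTL}, define $t_{ir}\in Y^0$ by
\[
\xi_i(u)=1+\hbar\sum_rh_{ir}u^{-r-1}=\exp\Bigl(\hbar\sum_rt_{ir}u^{-r-1}\Bigr).
\]
Then $Y^0$ is a polynomial ring on a basis of $\h$ and the $t_{ir}$ with $r\geq1$. Let $B$ be generated by $Y^0$ and the $x_{js}^\pm$, subject to \eqref{Y1}, \eqref{Y2} and
\begin{equation}\label{tx}
\sum_r[t_{ir},x_{js}^\pm]u^{-r-1}=\pm\frac1\hbar\log\Bigl(\frac{u-\sigma+\hbar d_{ij}}{u-\sigma-\hbar d_{ij}}\Bigr)x_{js}^\pm,
\qquad\sigma x_{js}^\pm=x_{j,s+1}^\pm.
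\end{equation}
Thus each polynomial generator $t$ of $Y^0$ satisfies $[t,x_{js}^\pm]=\delta_t(x_{js}^\pm)$, where $\delta_t$ is a $\C[\hbar]$-linear combination of the $D_{lk}$ that does not depend on the sign.

Use these relations to move each $x^-$ to the left and each $x^+$ to the right, and to order the generators of $Y^0$. This process terminates: compare words by the number of letters $x^\pm$, then by length, and compare rearrangements of one word lexicographically. The overlaps are $tt't''$, $x^+tt'$, $tt'x^-$ and $x^+tx^-$. They resolve because the $D_{lk}$ commute and $[D_{lk}x^+,x^-]+[x^+,D_{lk}x^-]$ reduces to zero. The diamond lemma \cite[Thm.~1.2]{Be} gives $B\cong F^-\otimes Y^0\otimes F^+$. In particular, $B$ is torsion free. Exponentiating \eqref{tx} yields
\[
u[\xi_i(u),x_{js}^\pm]-[\xi_i(u),x_{j,s+1}^\pm]=\pm\hbar d_{ij}\bigl(\xi_i(u)x_{js}^\pm+x_{js}^\pm\xi_i(u)\bigr),
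\]
and division by $\hbar$ shows that \eqref{Y3} holds in $B$. So $\bar Y$ maps to $B$, and the claim follows. Note that the $D_{lk}$ extend to derivations of $\bar Y$ which vanish on $Y^0$.

\emph{Step 2.} Suppose that a quotient $A$ of $\bar Y$ has a decomposition $A^-\otimes Y^0\otimes A^+$, with $A^\pm$ a quotient of $F^\pm$. Let $E\subset A^+$ be a $\C[\hbar]$-submodule which is stable under the $D_{lk}$ and commutes with every $x_{ks}^-$. Then $EY^0\subset Y^0E$ by \eqref{tx}, so the ideal generated by $E$ is $A^-\otimes Y^0\otimes A^+EA^+$. The decomposition therefore passes to the quotient by $E$. The same holds with the signs exchanged, by the anti-automorphism $x^+\leftrightarrow x^-$.

In $\bar Y$, the commutator of a positive relation \eqref{Y4} with $x_{ks}^-$ is a sum of at most two instances of \eqref{Y3}, and so vanishes. Hence the quotient $\widetilde Y$ of $\bar Y$ by \eqref{Y4} is $\widetilde Y^-\otimes Y^0\otimes\widetilde Y^+$.

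It remains to show that $\Lambda_\gamma S_{ij}$ commutes with every $x_{ks}^-$ in $\widetilde Y$. The centralizer of these elements is stable under the $D_{lk}$, so it suffices to treat $S_{ij}$. Only $k=i,j$ need attention. The standard $\mathfrak{sl}_2$ computation \cite[\S3.3]{Kac} gives $[S_{ij},x_{k0}^-]=0$. By Lemma~\ref{L:serre}, the derivation $D_{i1}-(p+1)D_{j1}$ kills $S_{ij}$. It sends $x_{ks}^-$ to a nonzero scalar multiple of $x_{k,s+1}^-$, so induction on $s$ finishes the proof.
\end{proof}

\section{Injectivity of the formal shift operator}\label{S:inj}

Fix $n\geq1$. For $\alpha,\beta\in Q_+$, consider the graded $\Lambda_\alpha\otimes\Lambda_\beta$-module
\[
M=M_{\alpha\beta}=(Y^-_\alpha\otimes_{\C[\hbar]}Y^+_\beta)/\hbar^n,
\]
and put $e=e_\alpha\otimes e_\beta$. Then $M[e^{-1}]=(\DD^-_\alpha\otimes_{\C[\hbar]}\DD^+_\beta)/\hbar^n$. The automorphism $\tau_1$ acts bijectively on $M$, compatibly with the substitution $w_{i,a}\mapsto w_{i,a}+1$. Since $\tau_1(e)$ has constant term $1$, it acts invertibly on $\widehat M$.

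\begin{lemma}\label{L:loc}
The natural map $M\to M[e^{-1}]$ and the map
\[
M[e^{-1}]\to\widehat M,\qquad e^{-k}m\mapsto\tau_1(e)^{-k}\tau_1(m),
\]
are both injective.
\end{lemma}

\begin{proof}
If $\tau_1(e)^{-k}\tau_1(m)=0$, then $\tau_1(m)=0$ and so $m=0$. This proves the injectivity of the second map and of the composite.
\end{proof}

\begin{theorem}\label{T:inj}
For every $\g$ and every $n\geq1$, the map $\DYg/\hbar^n\to\cYg/\hbar^n$ induced by $\Phi$ is injective. In particular, $\Phi$ is injective.
\end{theorem}

\begin{proof}
Let $\mathsf T=\Sym(\h\oplus\bigoplus_{i,\,r\neq0}\C H_{ir})$. The multiplication map
\[
\mu:\bigoplus_{\alpha,\beta}M_{\alpha\beta}[e^{-1}]\otimes_\C\mathsf T\to\DYg/\hbar^n,
\]
with $\mathsf T$ placed in the middle, is surjective modulo $\hbar$ and hence surjective. It is therefore enough to show that $\Phi\circ\mu$ is injective.

By Theorem~\ref{T:tri}, $\cYg/\hbar^n$ is the degree completion of $\bigoplus M_{\alpha\beta}\otimes_\C\mathsf S$. By \eqref{Phi}, the map $\Phi\circ\mu$ respects the summands, and on each of them it is the composite
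\[
M[e^{-1}]\otimes_\C\mathsf T\to\widehat M\otimes_\C\widehat{\mathsf S}\to(M\otimes_\C\mathsf S)^\wedge.
\]
The first arrow is the tensor product of the map of Lemma~\ref{L:loc} with the map $\mathsf T\to\widehat{\mathsf S}$ given by \eqref{Phi}. For graded vector spaces $U,U'$, the map $\widehat U\otimes\widehat{U'}\to(U\otimes U')^\wedge$ is injective. This handles the second arrow. It also shows that $\Sym(\widehat U)\to(\Sym U)^\wedge$ is injective, because symmetric powers are summands of tensor powers.

The series $(1+t)^r$, $r\in\Z$, are linearly independent. Hence the elements $\Phi(H_{ir})$, $r\neq0$, are linearly independent modulo $\h$, and $\mathsf T\to\widehat{\mathsf S}$ is injective. Thus the first arrow is injective as well. The last assertion follows because $\DYg$ is separated.
\end{proof}

\begin{corollary}\label{C:equiv}
$Y^+$ is torsion free if and only if $\Yg$ is torsion free, if and only if $\DYg$ is flat.
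\end{corollary}

\begin{proof}
An $\N$-graded torsion-free $\C[\hbar]$-module is free, and $Y^-$ is anti-isomorphic to $Y^+$. So the first equivalence follows from Theorem~\ref{T:tri}. A separated and complete $\C[\![\hbar]\!]$-module is topologically free exactly when it is torsion free \cite[Prop.~XVI.2.4]{Kas}. The second equivalence now follows from the inclusions $\Yg\subset\DYg\subset\cYg$.
\end{proof}

\section{Wheel conditions and the vacuum module}\label{S:wheel}

From now on we consider only positive halves and omit the superscript on generators. Write $Y^+/\hbar=U(\s^+)$ and $\DD^+/\hbar=U(\ft^+)$, where $\s^+$ and $\ft^+$ are the Lie algebras presented by \eqref{Y4} and \eqref{Y5} at $\hbar=0$. By Theorem~\ref{T:tri}, $\s^+$ is the sum of the positive weight spaces of $\s$. By Lemma~\ref{L:loc}, it is a subalgebra of $\ft^+$. Define the \emph{vacuum module}
\[
V=\DD^+\Big/\sum_{i\in\I,\,r\geq0}\DD^+X_{ir},\qquad\text{so that}\qquad V/\hbar=U(\ft^+)/U(\ft^+)\s^+.
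\]

\subsection{Correlation functions}

\begin{definition}
A \emph{wheel polynomial} is an element of $\Lambda_\beta$ which vanishes under the substitution \eqref{wheel} for every ordered pair $i\sim j$ with $n_i\geq1-a_{ij}$ and $n_j\geq1$. Wheel polynomials form a graded ideal $W_\beta$. The same conditions define $W_\beta^{(n)}\subset\Lambda_\beta/\hbar^n$. We call $\overline W_\beta=W_\beta^{(1)}$ the space of \emph{classical} wheel polynomials.
\end{definition}

Fix $n\geq1$ and let $R_n=\C[\hbar]/\hbar^n$. Put $\varepsilon_{ij}=1$ for $i<j$ and $\varepsilon_{ij}=-1$ for $i>j$, and define
\[
\omega_{ii}(u)=\frac u{u-\hbar d_i},\qquad
\omega_{ij}(u)=\frac{\varepsilon_{ij}}{u-\hbar d_{ij}}\ \ (i\sim j),\qquad
\omega_{ij}(u)=1\ \ (a_{ij}=0).
\]
Let $X_i(u)=\sum_{r\in\Z}X_{ir}u^{-r-1}$. For $F\in\Lambda_\beta[e^{-1}]/\hbar^n$, define an $R_n$-valued functional on the weight $\beta$ part of the free algebra on the $X_{ir}$ by
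\begin{equation}\label{pair}
\la X_{i_1}(u_1)\cdots X_{i_N}(u_N),F\ra=F(u_1,\dots,u_N)\prod_{a<b}\omega_{i_ai_b}(u_a-u_b).
\end{equation}
Here $u_a$ has colour $i_a$, and the factor indexed by $a<b$ is expanded in powers of $u_a^{-1}$. Clearly $\la fy,F\ra=\la y,fF\ra$ for $f\in\Lambda_\beta[e^{-1}]$. The relation \eqref{Y4} reads
\begin{equation}\label{loc}
(u-v-\hbar d_{ij})X_i(u)X_j(v)=(u-v+\hbar d_{ij})X_j(v)X_i(u).
\end{equation}
By the choice of $\omega_{ij}$, the functional \eqref{pair} kills the ideal generated by \eqref{loc} and by the relations \eqref{Y5} with $a_{ij}=0$.

\begin{proposition}\label{P:dual}
The map $F\mapsto\la\,\cdot\,,F\ra$ is a bijection from $W_\beta^{(n)}$ to the span of the homogeneous $\C[\hbar]$-linear maps $V_\beta\to R_n$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Fix $i\sim j$ and use the notation of Lemma~\ref{L:serre}. Let $\rho$ be the surjection $\Lambda_\gamma[e^{-1}]/\hbar^n\to R_n[w^{\pm1}]$ induced by $\rho_{ij}$. We claim that
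\begin{equation}\label{ann}
\la fS_{ij},G\ra=0\ \text{ for all }f\in\Lambda_\gamma[e^{-1}]\quad\Longleftrightarrow\quad\rho(G)=0.
\end{equation}
By Lemma~\ref{L:serre}, $\la S_{ij},G\ra$ depends only on $\rho(G)$, which gives one implication. Modulo $\hbar$ we have $\omega_{ii}=1$, and each commutator in $S_{ij}$ produces the difference of the two expansions of a simple pole, that is, a delta function. Hence $\la S_{ij},G\ra\equiv\pm\Res_w\rho(G)$ modulo $\hbar$. If $\rho(G)\neq0$, then $\hbar^k\rho(G)=\hbar^{n-1}g$ for some $k$ and some nonzero $g\in\C[w^{\pm1}]$. Choosing $l$ with $\Res_w(w^lg)\neq0$ and $f=\hbar^kw^l$ proves the converse.

\emph{Step 2.} For $y$ of weight $\gamma$, formula \eqref{pair} factors as
\begin{multline}\label{fact}
\la X_{j_1}(v_1)\cdots X_{j_k}(v_k)\,y\,X_{j_{k+1}}(v_{k+1})\cdots X_{j_l}(v_l),F\ra\\
=\la y,F(v,\cdot)\Psi(v,\cdot)\ra\prod_{a<b}\omega_{j_aj_b}(v_a-v_b).
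\end{multline}
Here $\Psi$ is the product of the factors $\omega$ linking some $v_a$ to a variable of $y$. It is a series in the $v_a$ with coefficients in $\Lambda_\gamma[e^{-1}]/\hbar^n$. If $F\in W_\beta^{(n)}$, then $\rho$ kills every coefficient of $F(v,\cdot)\Psi(v,\cdot)$. By \eqref{ann}, $\la\,\cdot\,,F\ra$ descends to $\DD_\beta^+$. It descends to $V_\beta$ because \eqref{pair} contains no negative power of $u_N$. It is homogeneous if $F$ is, and it determines $F$.

\emph{Step 3.} We check that every $m\in V/\hbar^n$ is killed by $X_{ir}$ for $r\gg0$. Suppose that $X_{kr}m=0$ for all $k$ and all $r\geq r_0$. For $r\geq r_0$, \eqref{Y4} gives $X_{i,r+1}X_{js}m=X_{ir}(X_{j,s+1}+\hbar d_{ij}X_{js})m$. Therefore
\[
X_{i,r_0+l}X_{js}m=\sum_k\binom lk(\hbar d_{ij})^{l-k}X_{ir_0}X_{j,s+k}m,
\]
which vanishes for $l\gg0$. The assertion follows by induction on weight.

\emph{Step 4.} Let $\xi:V_\beta\to R_n$ be homogeneous. By Step 3, the series
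\[
C=\xi\bigl(X_{i_1}(u_1)\cdots X_{i_N}(u_N)1\bigr)
\]
lies in the ring $R_n(\!(u_1)\!)\cdots(\!(u_N)\!)$. Set
\[
C'=C\prod_{a<b,\ i_a=i_b}(u_a-u_b-\hbar d_{i_a})\prod_{a<b,\ i_a\sim i_b}\varepsilon_{i_ai_b}(u_a-u_b-\hbar d_{i_ai_b}).
\]
By \eqref{loc} and \eqref{Y5}, exchanging $(i_a,u_a)$ with $(i_{a+1},u_{a+1})$ fixes $C'$ if $i_a\neq i_{a+1}$, and changes its sign if $i_a=i_{a+1}$. Any variable can thus be moved to the last position, so $C'$ contains no negative powers. It is a polynomial because $\xi$ is homogeneous. Dividing $C'$ by the Vandermonde determinant of each colour gives a homogeneous $F\in\Lambda_\beta/\hbar^n$, independent of the word, with $\xi=\la\,\cdot\,,F\ra$.

Finally, apply \eqref{fact} with $k=l$ and $y=fS_{ij}$. The left side vanishes and the last product is invertible. By \eqref{ann}, $\rho$ kills every coefficient of $F(v,\cdot)\Psi(v,\cdot)$. Up to sign and a monomial, $\Psi$ is now a power series in the $v_a^{-1}$ with constant term $1$. So $\rho$ kills every coefficient of $F(v,\cdot)$, and $F\in W_\beta^{(n)}$.
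\end{proof}

\subsection{A criterion for flatness}

\begin{theorem}\label{T:crit}
$Y_\beta^+$ is torsion free if and only if reduction modulo $\hbar$ maps $W_\beta$ onto $\overline W_\beta$.
\end{theorem}

\begin{proof}
Suppose that $W_\beta\to\overline W_\beta$ is onto. Every nonzero element of $Y_\beta^+$ has the form $\hbar^ly$, where $y$ has nonzero image $\bar y\in U(\s^+)$. For $k\gg0$, the nonzero element $e^{-k}\bar y$ lies in $U(\ft^+_{<0})$, where $\ft^+_{<0}$ is the part of $\ft^+$ of negative degree. Since $\ft^+_{<0}\cap\s^+=0$, the classical PBW theorem shows that $e^{-k}\bar y$ is nonzero in $V/\hbar$. By Proposition~\ref{P:dual} with $n=1$ and our assumption, there is $F\in W_\beta$ with $\la e^{-k}y,F\ra\not\equiv0$ modulo $\hbar$. Taking $n=l+2$, we get $\la\hbar^{l+1}e^{-k}y,F\ra\neq0$. So $\hbar^{l+1}y\neq0$. Thus $\hbar$ acts injectively on the graded module $Y_\beta^+$, which is therefore torsion free.

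Conversely, suppose that $Y_\beta^+$ is torsion free. Then so is its localization $\DD_\beta^+$. Choose ordered bases, homogeneous in weight and degree, of $\s^+$ and of a graded complement to $\s^+$ in $\ft^+$. Lift them homogeneously to $Y^+$ and $\DD^+$, respectively. Let $c$ and $b$ run over the ordered monomials in the first and second sets of lifts. The $c$ span $Y^+$, and the $bc$ span $\DD^+/\hbar^n$. It follows that the left ideal defining $V/\hbar^n$ is spanned by the $bc$ with $c\neq1$. By torsion freeness, the $bc$ of weight $\beta$ form an $R_n$-basis of $\DD_\beta^+/\hbar^n$. Hence $V_\beta/\hbar^n$ is free over $R_n$, with a homogeneous basis.

Every homogeneous functional on $V_\beta/\hbar$ therefore lifts to a homogeneous map $V_\beta\to R_n$. By Proposition~\ref{P:dual}, a homogeneous $f\in\overline W_\beta$ lifts to a homogeneous element of $W_\beta^{(n)}$ of the same degree. For $n>\deg f$, such an element comes from $W_\beta$.
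\end{proof}

\section{$\DYg$ as a flat deformation}\label{S:flat}

Throughout this section, when $i\sim j$ we write $p=-a_{ij}$ and $p'=-a_{ji}$, so that $d_ip=d_jp'$. A bar denotes reduction modulo $\hbar$.

\subsection{Strings}
The \emph{string} of colour $i$, length $m$ and centre $s$ is the set
\[
\{s+(k-\tfrac{m+1}2)d_i\hbar:1\leq k\leq m\}.
\]
A wheel condition says that a polynomial vanishes when $p+1$ variables of colour $i$ form a string centred at a variable of colour $j$.

Fix $\beta=\sum n_i\alpha_i$. A \emph{multipartition} is a tuple $\lambda=(\lambda^i)_{i\in\I}$ of partitions with $|\lambda^i|=n_i$. To each of its parts $a$, of colour $i_a$ and length $m_a$, attach a variable $s_a$. For $F\in\Lambda_\beta$, let $F_\lambda$ be the result of specializing the variables of $F$ to the corresponding strings with centres $s_a$. It lies in the subring $O_\lambda\subset\C[\hbar,(s_a)]$ of polynomials invariant under permutations of parts with equal colour and length.

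Choose a total order on multipartitions in which the sum of the squares of the parts is nondecreasing. The smallest multipartition has all parts equal to $1$, and its specialization is the identity. Set
\[
K_\lambda=\{F\in\Lambda_\beta:F_\nu=0\text{ for all }\nu>\lambda\},
\]
and define $\overline K_\lambda\subset\Lambda_\beta/\hbar$ by the same conditions. Let
\[
\Delta_\lambda=\prod_{\{a,b\}}\ \prod_{k=1}^{\min(m_a,m_b)}\Bigl((s_a-s_b)^2-\bigl(\tfrac{|m_a-m_b|}2+k\bigr)^2d_{i_a}^2\hbar^2\Bigr)\in O_\lambda,
\]
where the product is over pairs of distinct parts of the same colour. This is a product of pairwise non-proportional linear forms.

Consider the hyperplane $H$ defined by one of these forms, with $m_a\geq m_b$. On $H$, the strings $S,S'$ attached to $a,b$ have as union a string of length $m_a+k$, and as intersection a possibly empty string of length $m_b-k$. Replacing $S,S'$ by $S\cup S'$, $S\cap S'$ does not change the multiset of variables. Consequently:
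\begin{equation}\label{H}
\text{$F_\lambda|_H$ is a specialization of $F_\nu$, for the resulting multipartition $\nu>\lambda$.}
\end{equation}

\begin{lemma}\label{L:strings}
\leavevmode
\begin{enumerate}[font=\upshape]
\item The map $F\mapsto F_\lambda$ sends $K_\lambda$ onto $\Delta_\lambda O_\lambda$.
\item If $f\in\overline K_\lambda$, then $\overline\Delta_\lambda$ divides $f_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{H}, the image of $K_\lambda$ lies in $\Delta_\lambda O_\lambda$. So the successive quotients of the filtration $(K_\lambda)$ embed in the spaces $\Delta_\lambda O_\lambda$. We have $\deg\Delta_\lambda=\sum_i\la\lambda^i,\lambda^i\ra-|\beta|$, and the Hilbert series of $O_\lambda$ is $(1-q)^{-1}\prod_ib_{\lambda^i}(q)^{-1}$. Hall's identity \cite{Hall} (see also \cite[Ch.~II, (1.6)]{Mac}) states that
\[
\sum_{|\mu|=m}\frac{q^{\la\mu,\mu\ra-m}}{b_\mu(q)}=\frac1{(1-q)\cdots(1-q^m)}.
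\]
Thus the Hilbert series of the $\Delta_\lambda O_\lambda$ add up to that of $\Lambda_\beta$. This proves (1).

For (2), choose a lift $F\in K_\mu$ of $f$ with $\mu\geq\lambda$ as small as possible. If $\mu>\lambda$, then $f_\mu=0$, so $F_\mu=\hbar\Delta_\mu g$ with $g\in O_\mu$. By (1), we may subtract an element of $\hbar K_\mu$ to arrange that $F_\mu=0$. This contradicts minimality. So $F\in K_\lambda$, and (2) follows from (1).
\end{proof}

\subsection{The wheel factors}\label{ss:Z}
Assume \eqref{Div} in this subsection and the next. Put
\[
[m]_i=\sum_{k=1}^mq^{(k-\frac{m+1}2)d_i},
\]
with $[m]_i=0$ for $m\leq0$. We compare Laurent polynomials in $q^{1/2}$ coefficientwise. For $i\sim j$ and $m,n\geq0$, let
\[
A_{mn}=[m-p]_i[n]_j,\qquad B_{mn}=[m]_i[n-p']_j.
\]
These record the relative positions at which an $i$-string of length $m$ and a $j$-string of length $n$ contain a wheel of either of the two kinds.

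\begin{lemma}\label{L:convex}
\leavevmode
\begin{enumerate}[font=\upshape]
\item Either $A_{mn}\geq B_{mn}$ or $B_{mn}\geq A_{mn}$. Let $C_{mn}$ be the larger one.
\item For fixed $n$, there are $E_k\geq0$ such that $C_{mn}=\sum_{k=1}^m[m-k+1]_iE_k$ for all $m$. The same holds with the two colours exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m\leq p$ or $n\leq p'$, then one of $A_{mn},B_{mn}$ is zero. Otherwise, we may assume by symmetry that $p'=\kappa p$ with $\kappa\in\N$, so that $d_i=\kappa d_j$. Writing $[m]_i=(q^{md_i/2}-q^{-md_i/2})/(q^{d_i/2}-q^{-d_i/2})$ and expanding, one finds
\[
A_{mn}-B_{mn}=\operatorname{sgn}(\kappa m-n)\,[p]_i\,\bigl[\,|\kappa m-n|\,\bigr]_j.
\]
This proves (1).

For (2), omit $n$ from the notation. Set $E_k=C_k-[2]_iC_{k-1}+C_{k-2}$, with $C_0=C_{-1}=0$. The stated formula holds because $(1-[2]_it+t^2)^{-1}=\sum_l[l+1]_it^l$. We have $E_1=C_1\geq0$. Since $[l+1]_i+[l-1]_i\geq[2]_i[l]_i$ for all $l\in\Z$, both $G=A$ and $G=B$ satisfy $G_k+G_{k-2}\geq[2]_iG_{k-1}$ for $k\geq2$. By (1), we may choose $G$ so that $G_{k-1}=C_{k-1}$. Then
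\[
C_k+C_{k-2}\geq G_k+G_{k-2}\geq[2]_iC_{k-1}.\qedhere
\]
\end{proof}

Let $S$ be an $i$-string of length $m$ and centre $s$, and $T$ a $j$-string of length $n$ and centre $t$. If $i\sim j$ and $C_{mn}=\sum_lc_lq^l$, define
\[
Z(S,T)=\prod_l(s-t-l\hbar)^{c_l}.
\]
Put $Z(S,T)=1$ if $a_{ij}=0$ or $S$ is empty. Since $C_{mn}$ is invariant under $q\mapsto q^{-1}$, we have $Z(T,S)=\pm Z(S,T)$. For $i\sim j$,
\begin{equation}\label{degZ}
\deg Z(S,T)=\max\bigl(0,(m-p)n,m(n-p')\bigr)=mn-\min(mn,pn,p'm).
\end{equation}

The centres of the substrings of $S$ of length $k$ are the points $s+l\hbar$, where $l$ runs over the exponents in $[m-k+1]_i$. So Lemma~\ref{L:convex}(2) says that, for fixed $T$, the polynomial $Z(S,T)$ is a product over all substrings of $S$ of factors that depend only on the substring. A substring of both $S$ and $S'$ is a substring of both $S\cup S'$ and $S\cap S'$. Hence, whenever $S$, $S'$ and $S\cup S'$ are strings of the same colour,
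\begin{equation}\label{super}
Z(S,T)\,Z(S',T)\quad\text{divides}\quad Z(S\cup S',T)\,Z(S\cap S',T).
\end{equation}

Let $Z_\lambda\in O_\lambda$ be the product of the $Z(S,T)$ over all pairs of strings of $\lambda$ with colours $i<j$.

\begin{lemma}\label{L:classical}
If $f\in\overline W_\beta\cap\overline K_\lambda$, then $f_\lambda\in\overline\Delta_\lambda\overline Z_\lambda\overline O_\lambda$.
\end{lemma}

\begin{proof}
Take parts $a,b$ of colours $i\sim j$ and lengths $m,n$. Let $w$ be any variable of colour $j$, and expand $f$ in the differences $w_{i,1}-w,\dots,w_{i,m}-w$. Since $f$ vanishes when any $p+1$ of them do, every monomial involves at least $m-p$ of them. If $m\geq p$, then setting $w_{i,1}=\dots=w_{i,m}=s_a$ makes $f$ divisible by $(s_a-w)^{m-p}$ for each such $w$. Therefore $(s_a-s_b)^{(m-p)n}$ divides $f_\lambda$. In the same way, $(s_a-s_b)^{m(n-p')}$ divides $f_\lambda$ if $n\geq p'$. By \eqref{degZ}, $\overline Z_\lambda$ divides $f_\lambda$. Now use Lemma~\ref{L:strings}(2), noting that $\overline\Delta_\lambda$ and $\overline Z_\lambda$ are coprime.
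\end{proof}

\subsection{Lifting wheel polynomials}

\begin{proposition}\label{P:lift}
For every $\lambda$ and $g\in O_\lambda$, there is $F\in W_\beta\cap K_\lambda$ with $F_\lambda=\Delta_\lambda Z_\lambda g$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:strings}(1), choose $F\in K_\lambda$ with the required specialization. Then $Z_\nu$ divides $F_\nu$ for all $\nu\geq\lambda$. We correct $F$ by descending induction so that this holds for every $\nu$.

Let $\mu<\lambda$, and suppose that $Z_\nu$ divides $F_\nu$ for all $\nu>\mu$. We claim that
\begin{equation}\label{claim}
F_\mu\in(\Delta_\mu,Z_\mu)\subset\C[\hbar,(s_a)].
\end{equation}
Let $\ell$ be a linear factor of $\Delta_\mu$, with hyperplane $H$, and let $\nu>\mu$ be as in \eqref{H}. Then $F_\mu|_H$ is divisible by the corresponding specialization of $Z_\nu$. By \eqref{super}, that specialization is divisible by $Z_\mu|_H$. Thus
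\begin{equation}\label{ell}
F_\mu\in(\ell,Z_\mu)\quad\text{for every linear factor $\ell$ of $\Delta_\mu$.}
\end{equation}

We may assume that $\Delta_\mu$ and $Z_\mu$ are nonconstant. They are coprime, so they form a regular sequence, and the ideal they generate has no embedded primes. Each of its associated primes is therefore of the form $\mathfrak p=(\ell,\ell')$, with $\ell$ a linear factor of $\Delta_\mu$ and $\ell'$ a linear factor of $Z_\mu$. In any factor of $\Delta_\mu$, the coefficients of the variables $s_a$ of each colour sum to zero. This is false for $\ell'$. Hence $\ell$ is the only linear factor of $\Delta_\mu$ lying in $\mathfrak p$, and
\[
(\Delta_\mu,Z_\mu)_{\mathfrak p}=(\ell,Z_\mu)_{\mathfrak p}.
\]
Membership in an ideal can be tested at its associated primes, so \eqref{ell} implies \eqref{claim}.

Averaging over permutations of parts, write $F_\mu=\Delta_\mu g_1+Z_\mu g_2$ with $g_1,g_2\in O_\mu$. By Lemma~\ref{L:strings}(1), we may subtract from $F$ an element of $K_\mu$ whose specialization is $\Delta_\mu g_1$. This leaves $F_\nu$ unchanged for $\nu>\mu$ and makes $F_\mu$ divisible by $Z_\mu$. The induction is complete.

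Finally, let $i\sim j$, and take $\nu$ with one part $p+1$ of colour $i$ and all other parts equal to $1$. Since $C_{p+1,1}=1$, the divisibility of $F_\nu$ by $Z_\nu$ includes the wheel condition for $i,j$. So $F\in W_\beta$.
\end{proof}

\begin{corollary}\label{C:lift}
If \eqref{Div} holds, then $W_\beta\to\overline W_\beta$ is onto. Moreover, $\overline W_\beta\cong\bigoplus_\lambda\overline\Delta_\lambda\overline Z_\lambda\overline O_\lambda$ as graded vector spaces.
\end{corollary}

\begin{proof}
Filter $\overline W_\beta$ by its intersections with the $\overline K_\lambda$. By Lemma~\ref{L:classical}, the quotient indexed by $\lambda$ embeds in $\overline\Delta_\lambda\overline Z_\lambda\overline O_\lambda$. By Proposition~\ref{P:lift}, the reductions of elements of $W_\beta\cap K_\lambda$ already fill this space. Both statements follow by induction on $\lambda$.
\end{proof}

\subsection{The obstruction}

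\begin{proposition}\label{P:obs}
Suppose that $p<p'$ and that $p$ does not divide $p'$. Then $W_\beta\to\overline W_\beta$ is not onto for $\beta=(p+1)\alpha_i+(p'+1)\alpha_j$.
\end{proposition}

\begin{proof}
Let $s$ and $t$ be the means of the variables of colours $i$ and $j$, respectively, and set
\[
f=\prod_{b=1}^{p'+1}(s-w_{j,b})+(s-t)^{p'-p}\prod_{a=1}^{p+1}(w_{i,a}-t)-(s-t)^{p'+1}.
\]
If all the $w_{i,a}$ equal some $w_{j,b}$, then the first term vanishes and the other two cancel. If all the $w_{j,b}$ equal some $w_{i,a}$, then the second term vanishes and the other two cancel. So $f\in\overline W_\beta$. For the multipartition $\lambda$ with a single part of each colour, $f_\lambda=(s-t)^{p'+1}$.

If $f$ lifts to $W_\beta$, then it has a homogeneous lift $F$ of degree $p'+1$. The two wheel conditions show that $F_\lambda$ is divisible by $s-t-l\hbar$ for every $l$ in
\[
\{(k-\tfrac{p'}2)d_j:0\leq k\leq p'\}\ \cup\ \{(k-\tfrac p2)d_i:0\leq k\leq p\}.
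\]
These two arithmetic progressions have the same first term. The ratio of their steps is $d_i/d_j=p'/p$, which is not an integer, so their union has at least $p'+2$ elements. Hence $F_\lambda=0$, which contradicts $f_\lambda\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Part \eqref{m1} is Theorem~\ref{T:inj}. If \eqref{Div} holds, then $Y^+$ is torsion free by Corollary~\ref{C:lift} and Theorem~\ref{T:crit}. If \eqref{Div} fails for $i,j$, then Proposition~\ref{P:obs} and Theorem~\ref{T:crit} give nonzero $\hbar$-torsion in $Y_\beta^+$ for $\beta=(1-a_{ij})\alpha_i+(1-a_{ji})\alpha_j$. Since $Y^+\subset\Yg\subset\DYg$, this proves \eqref{m3}. Part \eqref{m2} now follows from Corollary~\ref{C:equiv}. \qed

\subsection{Proof of Theorem \ref{T:char}}
Let $\epsilon(\beta)=\sum_{i<j,\ i\sim j}n_in_j$. By \eqref{pair}, a classical wheel polynomial of degree $k$ pairs with the component of $V_\beta/\hbar$ of degree $\epsilon(\beta)-|\beta|-k$. By \eqref{degZ},
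\[
\deg\overline\Delta_\lambda\overline Z_\lambda=\epsilon(\beta)-|\beta|+\sum_i\la\lambda^i,\lambda^i\ra-\sum_{i<j}P_{ij}(\lambda^i,\lambda^j).
\]
Proposition~\ref{P:dual} and Corollary~\ref{C:lift} therefore identify the left side of the identity in the theorem with the character of $V/\hbar\cong\Sym(\ft^+/\s^+)$. In particular, $(\ft^+/\s^+)_{\beta,k}$ is finite-dimensional, and vanishes for $k\gg0$.

The derivations $\vartheta=\sum_iD_{i1}$ and $\partial:x_{ir}\mapsto rx_{i,r-1}$ of $\s^+$ have degrees $1$ and $-1$. They satisfy $[\partial,\vartheta]=|\beta|$ on $\s_\beta$. If $y\neq0$, choose $l$ with $\partial^ly\neq0=\partial^{l+1}y$. Then $\partial^{l+1}\vartheta y=(l+1)|\beta|\partial^ly\neq0$. So $\vartheta$ is injective on $\s_\beta$, and $\dim\s_{\beta,k}$ is nondecreasing in $k$.

On the other hand, $\dim\ft^+_{\beta,k}$ is finite, and it is periodic in $k$ because $e$ acts as an automorphism of $\ft^+$ which raises degrees by $|\beta|$ in weight $\beta$. It equals $\dim\s_{\beta,k}$ for $k\gg0$, so it is constant. It follows that $\mathsf R_\beta(q)\in\N[q]$ and that $\dim\ft^+_{\beta,k}=\mathsf R_\beta(1)$ for all $k$. Subtracting gives
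\[
\sum_k\dim(\ft^+/\s^+)_{\beta,k}\,q^k=\mathsf R_\beta(q)(q^{-1}+q^{-2}+\cdots),
\]
which proves the identity.

In simply-laced type, $P_{ij}(\lambda,\mu)$ equals $\la\lambda,\mu\ra$ if $i\sim j$, and is zero otherwise. Hua's formula \cite[Thm.~4.9]{Hua} states that the left side is then $\Exp(\sum_\beta A_\beta(q)z^\beta/(q-1))$, where $A_\beta$ is the Kac polynomial of any orientation of the Dynkin diagram. Hence $\mathsf R_\beta=A_\beta$. \qed

\end{document}
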